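\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\kf}{\mathfrak{k}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\sfr}{\mathfrak{s}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sl}{\operatorname{Sl}}
\newcommand{\Gl}{\operatorname{Gl}}
\newcommand{\Sp}{\operatorname{Sp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
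\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{The exact decay rate of automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let
$$X=G/K$$
be a Riemannian symmetric space of the noncompact type and $\Gamma<G$ a lattice with cusps. A cusp form $F$ on $\Gamma\backslash G$ tends to zero at infinity. The subject of this paper is the speed at which it does so.

Langlands showed that the decay is faster than polynomial (see \cite{HC}, \cite{MS}), and Bernstein, in unpublished work, that it is exponential. Kr\"otz and Opdam \cite{KO} turned Bernstein's idea into explicit estimates for Maa\ss{} forms. They continue $F$ to the crown domain and move the contours of its Fourier integrals. For Whittaker functions on $\Sl(n,\R)$ this gives the exponent $2\pi(y_1+\dots+y_{n-1})$. Later work supplied bounds of exponential type for all $K$-types \cite{GMP}, and bounds for $\Gl(n)$ which are uniform in the spectral parameter \cite{BHM}, \cite{BT}. As far as we know, the true exponent in higher rank has been accessible only where explicit formulas exist, for instance for holomorphic forms and for spherical Whittaker functions on split groups \cite{BH}, \cite{Gi}, \cite{Ri}. We determine it for every group, every $K$-type and every automorphic representation.

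Let us describe the answer. One goes to infinity along rays $nq\exp(tH)$. Here $H$ defines a cuspidal parabolic subgroup $LN$, we have $n\in N$, and $q$ lies in the symmetric space $Y$ of $L$. The eigenvalues $s>0$ of $\ad H$ filter $N$ by subgroups $N_{\geq s}$, and $F$ is the sum of its Fourier coefficients $F_\chi$ for the characters $\chi$ of the quotients $N_{\geq s}/N_{>s}$. Let $m_\chi(q)$ be the length of $d\chi$ in the Riemannian metric at $q$, and set
\begin{equation}\label{eq=intro}
\kappa_\chi(q)=\inf_{\gamma(0)=q}\ \frac12\int_0^\infty\left(|\gamma'(t)|^2+m_\chi(\gamma(t))^2\right)dt ,
\end{equation}
the infimum being over paths in $Y$. We prove the following.
\begin{itemize}
\item Each $F_\chi$ is bounded by $e^{-\kappa_\chi}$ times an explicit polynomial factor, uniformly on $X$, in $\chi$ and in the eigenvalue (Theorem \ref{th=upper}).
\item Unless $F_\chi=0$, the exponent $\kappa_\chi$ is attained near every point of $Y$ (Theorem \ref{th=lower}).
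\item Let $F\neq0$ and let $s_F$ be the lowest level which carries a non-zero coefficient. Then for every non-empty bounded open set $\omega\subset Y$,
$$\lim_{t\to\infty}e^{-s_Ft}\log\sup_{n\in N,\,q\in\omega}|F(nq\exp tH)|=-\inf_{q\in\omega}\ \min_\chi\kappa_\chi(q),$$
where $\chi$ runs over the characters of level $s_F$ with $F_\chi\ne0$ (Theorem \ref{th=main}).
\end{itemize}

For Hecke--Maa\ss{} cusp forms on $\Sl(n,\Z)$ with $n\geq3$, the true exponent exceeds $2\pi\sum y_j$ at every point. Along one ray it does so by a factor of at least $(n+1)/3$. Another consequence is that one can decide from the decay of a cusp form whether it is generic (Corollary \ref{cor=gen}).

The upper bound is an estimate of Agmon's type \cite{Ag}, made sharp by the convexity of $\kappa_\chi$. The main work lies in the lower bound. Lower bounds by the Agmon distance are classical for positive solutions \cite{CS}, but Fourier coefficients oscillate and are vector valued. We use complex scaling \cite{AC} to continue $F_\chi$ in the variable $T=e^{st}$ to a full half plane, which in general reaches far outside the crown. An argument modelled on the microlocal proof of Holmgren's theorem, in particular on Kashiwara's watermelon theorem (see \cite{Ho}, Ch.~9), then shows that the rate of decay satisfies a real eikonal equation. Of the invariant differential operators only the Casimir element is used.

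\section{The decay exponent}

This section has two parts. In the first we define $\kappa$ and establish the properties needed later. In the second we compute it in examples.

\subsection{Definition and first properties}

Let $G$ be a connected noncompact semisimple Lie group with finite center, $\theta$ a Cartan involution and $\gf=\kf\oplus\pf$. A positive multiple $B$ of the Killing form defines the norm $|Z|^2=-B(Z,\theta Z)$, the metric on $X$ and the Casimir element $\Omega$.

Fix $0\neq H\in\pf$, let $\gf_s$ be the eigenspaces of $\ad H$, and put
$$L=Z_G(H),\qquad N=\exp\gf_{>0},\qquad a_T=\exp(\log T\cdot H).$$
For $s>0$ we write $N_{\geq s}=\exp\gf_{\geq s}$ and $N_{>s}=\exp\gf_{>s}$.

Choose a maximal abelian $\af\subset\pf$ containing $H$ and a system of positive roots which are $\geq0$ on $H$. Let $\sfr$ be the sum of $\af$ and the positive root spaces. We identify $X$ with the group $S=\exp\sfr$, so that the metric becomes left invariant. An orthonormal frame $X_1,\dots,X_d$ of left invariant vector fields is given by an orthonormal basis of $\af$ together with the vectors $\sqrt2Z$, where $Z$ runs through orthonormal bases of the positive root spaces. We have
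$$[H,X_j]=s_jX_j,\qquad s_j\geq0 .$$
The subgroup $Y=S\cap L\simeq L/(K\cap L)$ is totally geodesic, it centralizes $a_T$, and $S=N\rtimes Y$. The projection $\pr:S\to Y$ is a Riemannian submersion. Functions on $Y$ will be regarded as functions on $X$ by means of $\pr$. The one exception is
$$\beta(x)=(1+d(e,x)^2)^{1/2}\qquad(x\in X).$$
It satisfies $|\nabla\beta|\leq1$, $\Delta\beta\leq C$ and $\beta\circ\pr\leq\beta$.

Until the end of Section \ref{sec=lower} we fix a non-trivial unitary character
$$\chi(\exp Z)=e^{i\xi(Z)}$$
of $N_{\geq1}$ which is trivial on $N_{>1}$. Thus $0\neq\xi\in\gf_1^*$. Characters of any other level $s$ are covered by replacing $H$ with $H/s$. Note that $\chi$ is invariant under conjugation by $N$. Define
$$m(q)=\sqrt2\,|\xi\circ\Ad(q)|\qquad(q\in Y).$$
Then $m(qa_T)=Tm(q)$. Along a unit speed geodesic of $Y$, the function $m^2$ has the form $\sum c_\nu e^{\nu t}$ with $c_\nu\geq0$ and bounded real $\nu$. Hence $m^2$ is convex, and
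\begin{equation}\label{eq=logm}
|\nabla m|\leq C_0\,m
\end{equation}
with $C_0$ independent of $\chi$.

\begin{dfn}
The \emph{decay exponent} $\kappa=\kappa_\chi$ is the function on $Y$ given by (\ref{eq=intro}), with the infimum taken over locally Lipschitz paths $\gamma:[0,\infty)\to Y$.
\end{dfn}

It does not depend on the scaling of $B$. Call a locally Lipschitz function $\Phi$ on $Y$ \emph{admissible} if $|\nabla\Phi|\leq m$ almost everywhere and $\Phi/m$ is bounded above.

\begin{lemma}\label{lem=kappa}
The decay exponent has the following properties.
\begin{enumerate}
\item $\kappa(qa_T)=T\kappa(q)$ and $m/C_0\leq\kappa\leq|H|\,m$.
\item $\kappa$ is the largest admissible function.
\item $\kappa$ is convex.
\end{enumerate}
\end{lemma}

\begin{proof}
Homogeneity follows on replacing $\gamma(t)$ by $\gamma(Tt)a_T$. The path $qa_{1/(1+ct)}$ with $c=m(q)/|H|$ gives $\kappa\leq|H|m$. A curve traversed with speed $m$ contributes $\int m\,ds$ to (\ref{eq=intro}), so $\kappa$ is admissible.

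Let $\Phi$ be admissible and let $\gamma$ be a path for which the integral in (\ref{eq=intro}) is finite. Then $\liminf m(\gamma(t))=0$, and therefore
$$\Phi(\gamma(0))\leq\int_0^\infty m|\gamma'|\,dt\leq\frac12\int_0^\infty(|\gamma'|^2+m^2)\,dt .$$
This proves (2). The remaining inequality in (1) holds because $m/C_0$ is admissible.

For (3), take two paths $\gamma_0,\gamma_1$ and let $\gamma(t)$ be the midpoint of $\gamma_0(t)$ and $\gamma_1(t)$. As $Y$ has non-positive curvature, $|\gamma'|\leq\frac12(|\gamma_0'|+|\gamma_1'|)$. As $m^2$ is convex, the integral for $\gamma$ is at most the mean of the integrals for $\gamma_0$ and $\gamma_1$.
\end{proof}

\subsection{Examples}

\begin{ex}\label{ex=sl}
(The special linear group) Let $G=\Sl(n,\R)$, let $B$ be the trace form, and let all simple roots $\alpha_j$ take the value $1$ on $H$. Take $\chi(x)=\exp(2\pi i\sum k_jx_{j,j+1})$ with all $k_j\neq0$. For diagonal $q$ put $y_j=q_j/q_{j+1}$ and $z_j=2\pi|k_j|y_j$. Then $m^2=2\sum z_j^2$. For $n=2$ we get $\kappa=z_1$, the exponent of the Bessel function.

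(a) For $\Phi=\sum z_j$ one has $|\nabla\Phi|^2=m^2-2\sum z_jz_{j+1}$. If $n\geq3$, then $\Phi$ stays admissible after a small bump is added at any given point. Hence
\begin{equation}\label{eq=strict}
\kappa>z_1+\dots+z_{n-1}\qquad(n\geq3).
\end{equation}

(b) Let $n=3$, $b_j=z_j^{2/3}$ and $\Phi=(b_1+b_2)^{3/2}$. Then
$$|\nabla\Phi|^2=2(b_1+b_2)(b_1^2-b_1b_2+b_2^2)=m^2 .$$
So $\Phi\leq\kappa$, and the paths $\gamma'=-\nabla\Phi$ give the opposite inequality. Thus
$$\kappa=(z_1^{2/3}+z_2^{2/3})^{3/2},$$
the exponent found by Bump and Huntley \cite{BH} for the spherical Whittaker function.

(c) For general $n$ put $w_j=j(n-j)$, $D=\sum w_j=n(n^2-1)/6$ and
$$\Phi=D\prod_j(z_j/\sqrt{w_j})^{w_j/D}.$$
Since $|\sum w_j\alpha_j|^2=2D$, the inequality of arithmetic and geometric means gives $|\nabla\Phi|\leq m$. Equality holds on the ray $z_j=T\sqrt{w_j}$, which is a gradient line of $\Phi$. On this ray, therefore,
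$$\kappa=\frac{n(n^2-1)}6\,T,\qquad\text{while}\qquad\sum z_j\leq\frac{n(n-1)}2\,T .$$
\end{ex}

\begin{ex}
(The symplectic group) Let $G=\Sp(n,\R)$ and let $LN$ be the Siegel parabolic, so that $Y$ is the cone of positive definite matrices $V$. Let $\chi(x)=e^{2\pi i\tr(\Sigma x)}$ with $\Sigma\ne0$ symmetric of any signature, and let $\mu_j$ be the eigenvalues of $V^{1/2}\Sigma V^{1/2}$. For the metric $\tr(V^{-1}dV)^2$ we have $m^2=4\pi^2\sum\mu_j^2$, and
$$\kappa=2\pi\sum|\mu_j| .$$
Indeed, along $V^{1/2}e^{tA}V^{1/2}$ one has $\mu_j'(0)=\mu_jA_{jj}$ in a suitable orthonormal eigenbasis, so the right hand side is admissible. It is attained by diagonal paths, for which the problem splits into $n$ copies of the one for $\Sl(2,\R)$. For $\Sigma>0$ we recover the exponent $2\pi\tr(\Sigma V)$ of holomorphic forms.
\end{ex}

\section{Sharp uniform upper bound for Fourier coefficients}

We first isolate the properties of Fourier coefficients which will be used. Let $(\tau,E)$ be a finite dimensional unitary representation of $K$, and let $\lambda\in\C$ and $r\geq0$.

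\begin{dfn}
A \emph{$\chi$-function} is a smooth map $F:G\to E$ such that $\Omega F=\lambda F$,
$$F(ngk)=\chi(n)\tau(k)^{-1}F(g)\qquad(n\in N_{\geq1},\ k\in K),$$
and
$$\|F\|_r:=\sup_{n\in N,\,q\in Y}e^{-r\beta(q)}|F(nq)|<\infty .$$
\end{dfn}

A scalar right $K$-finite function $W$ gives rise to a vector valued $F$ in the usual way, with $|F(g)|\asymp\sup_k|W(gk)|$. If $F$ is a $\chi$-function and $n\in N$, then $F(n\,\cdot)$ is a $\chi$-function of the same norm.

By the Iwasawa decomposition, $\Omega=\sum X_j^2-2H_\rho+\sum X_jR_j+R_0$ with $H_\rho\in\af$, $R_j\in\kf$ and $R_0\in U(\kf)$. Moreover $\Delta=\sum X_j^2-2H_\rho$ is the Laplacian of $X$. Hence on $S$ we have
\begin{equation}\label{eq=cas}
\Delta F+\sum_jA_jX_jF+A_0F=\lambda F
\end{equation}
with constant matrices $A_j$ determined by $\tau$. For $s_j\geq1$ put $\xi_j(p)=\xi(\Ad(p)X_j)$. These functions factor through $Y$ and vanish if $s_j>1$. Equivariance gives
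\begin{equation}\label{eq=equiv}
X_jF=i\xi_jF\quad(s_j\geq1),\qquad\sum_{s_j\geq1}X_j^2F=-\sum_{s_j\geq1}\xi_j^2F=-m^2F .
\end{equation}

For $M>0$ set
$$\Psi_M(t)=\begin{cases}1&t\leq M,\\ (et/M)^Me^{-t}&t\geq M.\end{cases}$$

\begin{thm}\label{th=upper}
There is a constant $c$, depending only on $G,B,H,\tau$ and $r$, such that with $M=c(1+|\lambda|^{1/2})$ every $\chi$-function satisfies
$$|F(nq)|\leq\|F\|_r\,e^{r\beta(q)}\,\Psi_M(\kappa_\chi(q))\qquad(n\in N,\ q\in Y).$$
\end{thm}

\begin{proof}
By translation we may take $n=e$. In this proof $C$ depends only on $G,B,H,\tau,r$.

Let $u=|F|$. Where $u>0$, define $g\geq0$ by $\sum|X_jF|^2=|\nabla u|^2+g^2u^2$. We have $|X_jF|\geq|X_ju|$ for all $j$, and $X_ju=0$ for $s_j\geq1$. So $g\geq m$ by (\ref{eq=equiv}). From $u\Delta u=\Re\langle\Delta F,F\rangle+g^2u^2$ and (\ref{eq=cas}) we get $\Delta u/u\geq g^2-C(1+g+|\nabla\log u|)-|\lambda|$. Therefore
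\begin{equation}\label{eq=kato}
\Delta\log u+|\nabla\log u|^2\geq m^2-C(1+m+|\nabla\log u|)-|\lambda| .
\end{equation}

Let $0<\e<1$ and $\ell=-\log(\Psi_M+\e)$. For $t>M$ one has
\begin{equation}\label{eq=ell}
0\leq\ell'\leq1,\qquad\ell'^2-\ell''=\frac{\Psi_M''}{\Psi_M+\e}\leq1-\frac Mt .
\end{equation}
We may assume $F\neq0$. Since $\ell$ is bounded, the function
$$w=\log u+\ell(\kappa)-(r+\e)\beta$$
attains its maximum on $X$, say at $x_0$. We claim that $\kappa(x_0)\leq M$ if $c$ is large. The claim gives $w\leq\log\|F\|_r$ everywhere, and the theorem follows as $\e\to0$.

Suppose $\kappa(x_0)>M$ and put $q_0=\pr(x_0)$. By Lemma \ref{lem=kappa}(3) there is a function $b\leq\kappa$ on $Y$ which is affine in normal coordinates at $q_0$ and has $b(q_0)=\kappa(q_0)$. By Lemma \ref{lem=kappa}(2) we have $|\nabla b|\leq m$ at $q_0$. On functions of $Y$, the Laplacians of $X$ and $Y$ differ by an invariant vector field. Hence $|\Delta b|\leq Cm$ at $x_0$.

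As $\ell$ is increasing, $\log u+\ell(b)-(r+\e)\beta$ has a maximum at $x_0$ too. At that point
$$\nabla\log u=-\ell'\nabla b+O(1),\qquad\Delta\log u\leq-\ell''|\nabla b|^2+C(1+m).$$
By (\ref{eq=ell}), the left side of (\ref{eq=kato}) is at most $(1-M/\kappa)m^2+C(1+m)$. Thus
$$Mm^2/\kappa\leq C(1+m)+|\lambda| .$$
On the other hand $Mm^2/\kappa\geq Mm/|H|$ and $m>M/|H|$. For large $c$ these inequalities are incompatible.
\end{proof}

\section{Holomorphic extension of Fourier coefficients to a half plane}

From now on $F$ is a fixed $\chi$-function, and constants may depend on it. The aim of this section is to continue $T\mapsto F(pa_T)$ to $\Re T\geq0$ with subexponential growth. For comparison, in Example \ref{ex=sl} the crown only allows $|\arg T|<\pi/(2n-2)$.

If $F_\phi(p)=F(pa_{e^{i\phi}})$ is defined by analytic continuation, then it satisfies (\ref{eq=equiv}). Since $\Ad(a_T)X_j=T^{s_j}X_j$, it also solves
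\begin{equation}\label{eq=twist}
\sum_je^{2is_j\phi}X_j^2U+\sum_je^{is_j\phi}B_jX_jU+B_0U=0 .
\end{equation}
Here the $B_j$ are the constant matrices for which the case $\phi=0$ is (\ref{eq=cas}). By a \emph{$\phi$-solution} we mean a smooth $U:S\to E$ which satisfies (\ref{eq=twist}) and is left $\chi$-equivariant under $N_{\geq1}$. We put
$$s_*=\max\{s_j\mid s_j<1\}\in[0,1).$$

\begin{lemma}\label{lem=local}
There are $\delta,C>0$ with the following property. Let $|\phi|\leq\pi/2$, $p\in S$, $0<\eta\leq1$, and let $U$ be a $\phi$-solution. Then $y\mapsto U(p\exp y)$ extends holomorphically to $\{y\in\sfr_\C\mid|y|\leq\delta\eta\}$, and on this set
$$|U(p\exp y)|^2\leq C\eta^{-d}e^{C\eta m(p)}\int_{y'\in\sfr,\,|y'|<\eta}|U(p\exp y')|^2\,dy' .$$
\end{lemma}

\begin{proof}
By (\ref{eq=equiv}), the first sum in (\ref{eq=twist}) equals $\sum c_jX_j^2U+(1-e^{2i\phi})m^2U$, where $c_j=e^{2is_j\phi}$ for $s_j<1$ and $c_j=1$ otherwise. We have $\Re(e^{-is_*\phi}c_j)\geq\cos(s_*\pi/2)>0$, so $\sum c_jX_j^2$ is uniformly strongly elliptic.

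Let $\mu=m(p)$. Then $(1-e^{2i\phi})m(p\exp y)^2=\mu^2V(y)$, where $V$ is entire and locally bounded, uniformly in $p$ and $\phi$. We remove the large parameter $\mu$ by adding two variables. The function $e^{\Lambda\mu(\sigma_1+i\sigma_2)}U(p\exp y)$ solves a system with principal part
$$\sum c_jX_j^2+\partial_{\sigma_1}^2+\partial_{\sigma_2}^2+\Lambda^{-2}V\partial_{\sigma_1}^2$$
and with the lower order terms of (\ref{eq=twist}). For a large fixed $\Lambda$, this system is elliptic on the unit ball and has analytic coefficients, uniformly in $p$ and $\phi$.

Solutions of such systems extend to a complex ball of fixed radius, where they are bounded by a fixed multiple of their $L^2$-norm on the real unit ball \cite{MN}. We apply this after rescaling the ball of radius $\eta$.
\end{proof}

Take $\eta=1$ and $y\in i\R H$, and apply the lemma finitely many times. We find that $T\mapsto F(pa_T)$ continues holomorphically to $\{\Re T\geq0\}\setminus\{0\}$, and that each $F_\phi$ is a $\phi$-solution. In view of (\ref{eq=logm}) we also obtain the rough bound
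\begin{equation}\label{eq=rough}
|F_\phi(nq\exp y)|\leq Ce^{r\beta(q)+Cm(q)}
\end{equation}
for $n\in N$, $q\in Y$, $|\phi|\leq\pi/2$ and $y\in\sfr_\C$ with $|y|\leq\delta$.

The next lemma removes the exponential growth. Fix $R$ with $e^{(r-R)\beta}\in L^2(X)$, and write $\|\cdot\|$ for the norm of $L^2(X)$.

\begin{lemma}\label{lem=sect}
There are $c_1,C>0$ with the following property. Let $|\phi|<\pi/2$ and $0<\e\leq c_1\cos\phi$. If $U$ is a $\phi$-solution with $e^{-R\beta-\e m}U\in L^2(X)$, then
$$\|e^{-R\beta}U\|\leq2\,\|\mathbf 1_{\{m\leq C/\cos\phi\}}\,e^{-R\beta}U\| .$$
\end{lemma}

\begin{proof}
Let $w\geq0$ be Lipschitz with compact support. Pair (\ref{eq=twist}) with $w^2U$, multiply by $e^{-i\phi}$, integrate by parts and take real parts. The terms with $s_j>1$ vanish, and for $0\leq s_j\leq1$ we have $\Re e^{i(2s_j-1)\phi}\geq\cos\phi$. The divergences of the $X_j$ are constant. Hence
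$$\cos\phi\,\|w\nabla U\|^2\leq C\|w\nabla U\|\bigl(\|\,|\nabla w|U\|+\|wU\|\bigr)+C\|wU\|^2 .$$
Since $|\nabla U|\geq m|U|$, it follows that
$$\cos\phi\,\|wmU\|\leq C\bigl(\|\,|\nabla w|U\|+\|wU\|\bigr).$$

Put $w_k=\exp(-R\beta-\e(m-k)_+)$. Then $w_kU\in L^2(X)$ and $|\nabla w_k|\leq(R+C_0\e m)w_k$. We apply the last inequality to $w=\zeta w_k$, where the cut-off functions $\zeta$ increase to $1$ and have $|\nabla\zeta|\leq1$. For small $c_1$ the term containing $\e m$ is absorbed by the left side. We obtain
$$\|w_kmU\|\leq M_0\|w_kU\|,\qquad M_0=C/\cos\phi .$$
So the part of $w_kU$ on $\{m>2M_0\}$ has norm at most $\frac12\|w_kU\|$. Now let $k\to\infty$.
\end{proof}

\begin{prop}\label{prop=half}
For every bounded $\omega\subset Y$ there is a $C>0$ such that
$$|F(nqa_T)|\leq\exp(C|T|^{1/2})\qquad(n\in N,\ q\in\omega,\ \Re T\geq0,\ |T|\geq1).$$
\end{prop}

\begin{proof}
Fix $n\in N$ and $\phi_0<\pi/2$. Put $U_\phi=F_\phi(n\,\cdot)$ and $\e=c_1\cos\phi_0$. Choose $\eta$ in Lemma \ref{lem=local} so small that $C\eta\leq2\e$.

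Suppose that $e^{-R\beta}U_\phi\in L^2(X)$, as is the case for $\phi=0$. Integrating the estimate of Lemma \ref{lem=local} over $p$ gives $e^{-R\beta-\e m}U_{\phi'}\in L^2(X)$ for $|\phi'-\phi|\leq\delta\eta/|H|$. If $|\phi'|\leq\phi_0$, then Lemma \ref{lem=sect} gives $e^{-R\beta}U_{\phi'}\in L^2(X)$. Finitely many steps cover $[-\phi_0,\phi_0]$, and $\phi_0$ was arbitrary. By Lemma \ref{lem=sect} and (\ref{eq=rough}),
$$\|e^{-R\beta}U_\phi\|\leq\exp(C/\cos\phi)\qquad(|\phi|<\pi/2)$$
with $C$ independent of $n$ and $\phi$.

Given $T$, put $\eta=|T|^{-1/2}$. Choose $\phi$ within $\delta\eta/|H|$ of $\arg T$ such that $1/\cos\phi\leq C/\eta$. Lemma \ref{lem=local}, applied to $U_\phi$ at $p=qa_{|T|}$, yields
$$|F(nqa_T)|\leq C|T|^C\exp(C\eta|T|+C/\eta).$$
This is the assertion.
\end{proof}

\section{Sharp lower bound for Fourier coefficients}\label{sec=lower}

In this section $F\neq0$ is a $\chi$-function. For a non-empty bounded open set $\omega\subset Y$ put
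$$u_\omega(T)=\log\sup_{n\in N,\,q\in\omega}|F(nqa_T)| .$$
Our goal is the following result.

\begin{thm}\label{th=lower}
For every non-empty bounded open set $\omega\subset Y$,
$$\lim_{T\to+\infty}\frac{u_\omega(T)}T=-\inf_\omega\kappa_\chi .$$
\end{thm}

\subsection{The rate function}

We recall a theorem of Ahlfors and Heins \cite{AH}. Let $v\leq0$ be subharmonic on $\Re T>0$ with $v\not\equiv-\infty$, and put $a=\inf(-v(T)/\Re T)$. Then $v(T)/T\to-a$ as $T\to+\infty$ outside a set of finite logarithmic length.

The function $u_\omega$ is subharmonic on $\Re T>0$. It is not identically $-\infty$, because $F$ is analytic. By Proposition \ref{prop=half}, the theorem applies to $u_\omega(T+1)-C\Re(T+1)^{1/2}$. We obtain a number $a(\omega)\in[0,\infty)$ such that
\begin{equation}\label{eq=PL}
u_\omega(T)\leq-a(\omega)\Re T+C_\omega|T|^{1/2}\qquad(\Re T\geq1)
\end{equation}
and
\begin{equation}\label{eq=AH}
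u_\omega(T)/T\to-a(\omega)
\end{equation}
as $T\to+\infty$ outside a set of finite logarithmic length.

The number $a(\omega)$ increases when $\omega$ shrinks. Define the \emph{rate function} of $F$ by
$$\varrho(q)=\sup_{\omega\ni q}a(\omega)\in[0,\infty].$$
It is lower semicontinuous and satisfies $\varrho(qa_T)=T\varrho(q)$. By compactness $a(\omega)\geq\inf_{\overline\omega}\varrho$, so $\varrho\not\equiv\infty$. We must show that $\varrho\leq\kappa$.

\subsection{The eikonal equation}

The differential equation alone would allow $|\nabla\varrho|>m$, at the price of rapid oscillation along the level sets of $\varrho$. The next proposition shows that (\ref{eq=PL}) excludes such oscillation.

\begin{prop}\label{prop=eik}
Let $\psi$ be a smooth real function near $q_0\in Y$ with $\psi\leq\varrho$ and $\psi(q_0)=\varrho(q_0)$. Then $|\nabla\psi(q_0)|=m(q_0)$.
\end{prop}

\begin{proof}
We may replace $\psi$ by a quadratic polynomial in analytic coordinates which lies below $\psi$ near $q_0$ and has the same value and gradient there. So assume that $\psi$ is analytic.

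\smallskip
\emph{Step 1: Rescaling.} By (\ref{eq=AH}) there are $T_k\to\infty$, $n_k\in N$ and $q_k\to q_0$ such that the points $p_k=n_kq_ka_{T_k}$ satisfy
$$\log|F(p_k)|\geq-T_k(\psi(q_0)+o(1)).$$
Let $\sfr'$ be the span of the $X_j$ with $s_j<1$. For $y\in\sfr'_\C$ let $y^0$ be the component commuting with $H$. Put
$$f_k(t,y)=F(p_k\exp(y)a_t)\,\exp\bigl(T_kt\,\psi(q_k\exp y^0)\bigr).$$
Then
\begin{equation}\label{eq=f0}
\log|f_k(1,0)|\geq-o(T_k).
\end{equation}

For $t=|t|e^{i\phi}$, the first factor of $f_k$ is $F_\phi\bigl(p_ka_{|t|}\exp(\Ad(a_{|t|})^{-1}y)\bigr)$. By (\ref{eq=rough}) there is therefore a $\delta_1>0$ such that, for large $k$, the function $f_k$ is holomorphic near
$$\mathcal D=\{(t,y)\mid t\neq0,\ |\arg t|\leq\pi/4,\ |y|\leq\delta_1\min(1,|t|)^{s_*}\}$$
and
\begin{equation}\label{eq=fc}
\log|f_k(t,y)|\leq CT_k|t|\qquad((t,y)\in\mathcal D,\ T_k|t|\geq2).
\end{equation}

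For real $y$ there is a better bound. In that case $p_k\exp(y)a_t=nqa_{T_kt}$ with $n\in N$ and $q=q_k\exp y^0$. For small $\delta_1$, the point $q$ stays in a compact set on which $\psi\leq\varrho$. Given $\e'>0$, cover this set by finitely many $\omega$ with $a(\omega)\geq\sup_\omega\psi-\e'/2$. Then (\ref{eq=PL}) gives
\begin{equation}\label{eq=fr}
\log|f_k(t,y)|\leq\e'T_k|t|+C_{\e'}\qquad((t,y)\in\mathcal D,\ y\text{ real},\ T_k|t|\geq2).
\end{equation}

\smallskip
\emph{Step 2: Slow growth in complex directions.} Let $0<\e<1/2$ and $\nu=\delta_1\e^{2+s_*}/4$. We claim that
\begin{equation}\label{eq=slow}
\sup_{y\in\sfr'_\C,\ |y|\leq\nu}\log|f_k(1,y)|\leq\bigl(C_1\e^{1-s_*}\nu+o(1)\bigr)T_k
\end{equation}
with $C_1$ independent of $\e$.

On the half plane $\Re z\geq0$ consider $g(z)=\sqrt{z^2+\e^4}-z$. We have $|g|\leq\e^2$, and $g$ is purely imaginary on the part $|\Im z|\geq\e^2$ of the boundary. At $z_0=1-\e^2$ we have $g(z_0)\geq\e^4/3$. Write $y=y'+iy''$ with $y',y''\in\sfr'$ and put
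$$t(z)=\sqrt{z+\e^2},\qquad y(z)=y'+i\,\frac{g(z)}{g(z_0)}\,y'' .$$
Then $(t(z_0),y(z_0))=(1,y)$. As $|t(z)|\geq\e$ and $|y(z)|\leq4\nu\e^{-2}=\delta_1\e^{s_*}$, the whole curve lies in $\mathcal D$.

The function $\log|f_k(t(z),y(z))|$ is subharmonic. By (\ref{eq=fc}) it is bounded above by a multiple of $1+|z|^{1/2}$, so it is majorized by the Poisson integral of its boundary values. Where $|\Im z|\geq\e^2$ on the boundary, $y(z)$ is real and (\ref{eq=fr}) applies. The rest of the boundary has harmonic measure $O(\e^2)$ at $z_0$, and there (\ref{eq=fc}) gives the bound $2CT_k\e$. Hence
$$\log|f_k(1,y)|\leq C(\e^3+\e')T_k+C_{\e'} .$$
Since $\e'$ is arbitrary and $\e^3=4\delta_1^{-1}\e^{1-s_*}\nu$, this proves (\ref{eq=slow}).

\smallskip
\emph{Step 3: A point with small derivatives.} Write $f_k(y)=f_k(1,y)$ and $\sigma=4C_1\e^{1-s_*}$, and take $\e$ so small that $\sigma\leq1$. Let $y_k$ maximize $|f_k(y)|e^{-\sigma T_k|y|}$ on the complex ball $|y|\leq\nu$. By (\ref{eq=f0}) and (\ref{eq=slow}), for large $k$ we have $|y_k|\leq\nu/2$ and $f_k(y_k)\neq0$. Moreover
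$$|f_k(y)|\leq|f_k(y_k)|\,e^{\sigma T_k|y-y_k|}\qquad(|y|\leq\nu).$$
Cauchy's estimate on the ball of radius $1/(\sigma T_k)$ about $y_k$ gives
\begin{equation}\label{eq=cauchy}
|\partial^\alpha f_k(y_k)|\leq C(\sigma T_k)^{|\alpha|}|f_k(y_k)|\qquad(|\alpha|\leq2).
\end{equation}

\smallskip
\emph{Step 4: The differential equation at this point.} The map $y\mapsto p_k\exp y$ parameterizes a transversal to the normal subgroup $N_{\geq1}$. For $s_j<1$, the operator $X_j$ acts on $\chi$-equivariant functions in these coordinates as
$$\partial_j+\sum_{s_l<1}c_{jl}(y)\,\partial_l+iT_k\sum_{s_l=1}c_{jl}(y)\,\xi_l(q_k).$$
Here the $c_{jl}$ are analytic, independent of $k$, and vanish at $y=0$. Also $m(p_k\exp y)^2=T_k^2m(q_k\exp y^0)^2$. By (\ref{eq=equiv}), equation (\ref{eq=cas}) thus becomes a differential equation in $y$, which remains valid for small complex $y$.

Insert $F(p_k\exp y)=f_k(y)\exp(-T_k\psi(q_k\exp y^0))$, evaluate at $y_k$ and divide by $T_k^2$. With (\ref{eq=cauchy}) we obtain
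$$\bigl|\,|\nabla\psi(q_0)|^2-m(q_0)^2\bigr|\cdot|f_k(y_k)|\leq C\bigl(\sigma+\nu+o(1)\bigr)|f_k(y_k)| ,$$
where $C$ is independent of $\e$. Let $k\to\infty$ and then $\e\to0$.
\end{proof}

We now integrate this equation. The argument is the usual one for semicontinuous solutions of Hamilton--Jacobi equations (cf.\ \cite{BJ}).

\begin{cor}\label{cor=rate}
One has $\varrho\leq\kappa$.
\end{cor}

\begin{proof}
Let $\varrho(q_0)<\infty$, $\eta>0$ and $d(q_0,q_1)\leq\eta$. Let $\mu$ exceed the maximum of $m$ on the closed ball of radius $3\eta$ about $q_0$. Choose a smooth $h$ on $[0,2\eta)$ with $h(t)=\mu t$ for $t\leq\eta$, with $h'\geq\mu$, and with $h(t)\to\infty$ as $t\to2\eta$.

The lower semicontinuous function $\varrho+h(d(\cdot,q_1))$ attains a finite minimum on the open ball of radius $2\eta$ about $q_1$. If this happened at a point other than $q_1$, then $\psi=\mathrm{const}-h(d(\cdot,q_1))$ would contradict Proposition \ref{prop=eik}. Hence
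$$\varrho(q_1)\leq\varrho(q_0)+\mu\,d(q_0,q_1).$$
Taking $\eta$ large shows that $\varrho$ is finite everywhere. Taking $\eta$ small shows that $\varrho$ is locally Lipschitz with $|\nabla\varrho|\leq m$. By homogeneity $\varrho=H\varrho\leq|H|m$. So $\varrho$ is admissible, and Lemma \ref{lem=kappa}(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th=lower}]
Theorem \ref{th=upper} gives $\limsup u_\omega(T)/T\leq-\inf_\omega\kappa$.

Let $q\in\omega$. For small $\eta>0$ there is a neighborhood $\omega'$ of $q$ with $\omega'a_t\subset\omega$ for all $t\in[1,1+\eta]$. If $T$ is large, then the interval $[T,(1+\eta)T]$ contains a point $T'$ outside the exceptional set in (\ref{eq=AH}) for $\omega'$. By Corollary \ref{cor=rate} we have $a(\omega')\leq\kappa(q)$. Hence
$$u_\omega(T)\geq u_{\omega'}(T')\geq-(1+\eta)(\kappa(q)+o(1))\,T .$$
As $\eta$ and $q$ are arbitrary, the theorem follows.
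\end{proof}

\section{Exponential decay of automorphic forms}

We now assemble the Fourier coefficients. Let $\Gamma<G$ be a lattice. By an \emph{automorphic form} we mean a smooth $F:G\to E$ of moderate growth with
$$F(\gamma gk)=\tau(k)^{-1}F(g)\quad(\gamma\in\Gamma,\ k\in K),\qquad\Omega F=\lambda F .$$
This covers all $K$-finite vectors in irreducible automorphic representations.

Call $H$ \emph{cuspidal} if $\Gamma_s=\Gamma\cap N_{\geq s}$ is cocompact in $N_{\geq s}$ for every $s>0$. In real rank one this holds at each cusp. For arithmetic $\Gamma$ it holds whenever $LN$ is a rational parabolic subgroup and $H$ lies in the open chamber of its $\mathbb Q$-split component, since the groups $N_{\geq s}$ are then rational. The corresponding rays $nq\exp(tH)$ account for all eventually distance minimizing geodesics in $\Gamma\backslash X$ (see \cite{JM}).

\subsection{The main theorem}

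Let $H$ be cuspidal. Write $\Lambda_s$ for the set of non-trivial characters of the torus $N_{\geq s}/N_{>s}\Gamma_s$. For $\chi\in\Lambda_s$ put
$$F_\chi(g)=\int_{\Gamma_s\backslash N_{\geq s}}F(ng)\overline{\chi(n)}\,dn ,$$
with $dn$ of total mass one. Let $F_N$ be the constant term of $F$ along $N$. Fourier expansion on these tori, beginning with the largest $s$, gives
\begin{equation}\label{eq=fourier}
F=F_N+\sum_{s>0}\ \sum_{\chi\in\Lambda_s}F_\chi .
\end{equation}
If $F\neq F_N$, let $s_F$ be the least $s$ such that $F_\chi\neq0$ for some $\chi\in\Lambda_s$, and define
$$\kappa_F(q)=\min\{\kappa_\chi(q)\mid\chi\in\Lambda_{s_F},\ F_\chi\neq0\}\qquad(q\in Y).$$
The minimum exists and is positive by Lemma \ref{lem=kappa}(1). As $(\Gamma\cap N)\backslash N$ is compact, $\|F\|_r<\infty$ for some $r\geq0$. For cusp forms one has $F_N=0$ and may take $r=0$.

\begin{thm}\label{th=main}
{\rm (Exact rate of decay)} Let $F$ be an automorphic form and let $H$ be cuspidal.
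\begin{enumerate}
\item With $M=c(1+|\lambda|^{1/2})$, where $c$ depends only on $G,B,H,\tau,r$, one has for all $n\in N$ and $q\in Y$
$$|(F-F_N)(nq)|\leq\|F\|_r\,e^{r\beta(q)}\sum_{\chi:\,F_\chi\neq0}\Psi_M(\kappa_\chi(q)).$$
\item If $F\neq F_N$, then for every non-empty bounded open set $\omega\subset Y$,
$$\lim_{t\to\infty}e^{-s_Ft}\log\sup_{n\in N,\,q\in\omega}|(F-F_N)(nq\exp tH)|=-\inf_\omega\kappa_F .$$
\end{enumerate}
\end{thm}

\begin{proof}
For $\chi\in\Lambda_s$, the function $F_\chi$ is a $\chi$-function with respect to $H/s$, and $\|F_\chi\|_r\leq\|F\|_r$. Only finitely many $s$ occur, and $\Psi_M$ increases with $M$. So (1) follows from (\ref{eq=fourier}) and Theorem \ref{th=upper}.

We turn to (2). For $\chi\in\Lambda_s$ we have $\kappa_\chi(q\exp tH)=e^{st}\kappa_\chi(q)$. On $\omega$ we have $\kappa_\chi\geq c_\omega|\xi|$, and $\xi$ runs through the non-zero points of a lattice. Also $\Psi_M(x)\leq C_\e e^{-(1-\e)x}$ for each $\e>0$. For large $t$, the sum in (1) at the points $q\exp tH$, $q\in\omega$, is therefore at most
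$$C_\e\exp\bigl(-(1-2\e)e^{s_Ft}\inf_\omega\kappa_F\bigr).$$
This gives the upper bound. For the lower bound, each $F_\chi$ is an average of $N$-translates of $F-F_N$ against $\overline\chi$. Hence
$$\sup_{n\in N}|F_\chi(ng)|\leq\sup_{n\in N}|(F-F_N)(ng)| .$$
Now apply Theorem \ref{th=lower} with $T=e^{s_Ft}$ to each non-zero $F_\chi$ with $\chi\in\Lambda_{s_F}$.
\end{proof}

\subsection{Cusp forms}

Let $\Gamma$ be arithmetic and let $LN$ be a minimal rational parabolic subgroup. Choose $H$ in its $\mathbb Q$-split component so that all simple roots take the value $1$. Then the levels are integers, and $\Lambda_1$ consists of the non-trivial characters of $(\Gamma\cap N)\backslash N$. Call a cusp form \emph{generic} at this cusp if $F_\chi\neq0$ for some $\chi\in\Lambda_1$. By cuspidality such a $\chi$ is non-degenerate.

\begin{cor}\label{cor=gen}
Let $F\neq0$ be a cusp form and $\omega\subset Y$ a non-empty bounded open set. Then, as $T\to\infty$,
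$$\sup_{n\in N,\,q\in\omega}|F(nqa_T)|=\exp\bigl(-(c_F+o(1))\,T^{s_F}\bigr),\qquad c_F=\inf_\omega\kappa_F\in(0,\infty).$$
The number $s_F$ is an integer between $1$ and the height of the highest root. It equals $1$ if and only if $F$ is generic.
\end{cor}

\begin{proof}
This is Theorem \ref{th=main}(2) with $F_N=0$ and $T=e^t$.
\end{proof}

\begin{ex}
Let $F$ be a non-zero Hecke--Maa\ss{} cusp form for $\Sl(n,\Z)$. Its first Whittaker coefficient does not vanish. In Example \ref{ex=sl} the function $m$, and hence $\kappa$, increases with each $|k_j|$. So $s_F=1$, and $\kappa_F$ is the function $\kappa$ of that example with $z_j=2\pi y_j$. In particular $\kappa_F$ does not depend on $F$. For $n=3$ it equals
$$2\pi\,(y_1^{2/3}+y_2^{2/3})^{3/2}.$$
\end{ex}

\section{Final Remarks}

\begin{rem}
(Comparison with the crown) The rates in \cite{KO}, Subsection 11.3, are described there as sharp. The computation in Subsection 12.1 of that paper shows, for $n=3$, that the constant $2\pi$ in $2\pi\sum y_j$ cannot be increased. This agrees with Example \ref{ex=sl}(b), as $\kappa/z_1\to1$ for $z_2/z_1\to0$. However, by (\ref{eq=strict}) and Theorem \ref{th=lower}, the linear form is not the true exponent on any ray $qa_T$ when $n\geq3$.

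The reason is structural. Moving the contour of a Fourier integral by $\exp(iZ)$ gains the exponent $\xi(Z)$. A supremum of such gains is a convex function of $\xi$, and $(z_1^{2/3}+z_2^{2/3})^{3/2}$ is not convex.
\end{rem}

\begin{rem}
(Toda and Nahm) In Example \ref{ex=sl}, the Euler--Lagrange equation of (\ref{eq=intro}) is the open Toda lattice in imaginary time. In general it is a graded form of Nahm's equations, which underlie Kronheimer's hyperk\"ahler metrics on nilpotent orbits \cite{Kr}. The expression in Example \ref{ex=sl}(b) also appears in the hyperk\"ahler potential computed by Kobak and Swann \cite{KS}. We have not used this relation.
\end{rem}

\begin{rem}
(What remains open) The upper bound in Theorem \ref{th=main} is uniform on $X$, whereas the lower bound is proved in neighborhoods of each ray separately. We have not determined the second term in the asymptotics of $\log|F|$, and we make no claim that the factor $(e\kappa/M)^M$ is optimal.
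\end{rem}

\end{document}
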